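# Finite-time pinch-off of an ideal fluid drop in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth irrotational solution of the two-dimensional free boundary Euler equations, without surface tension or forcing, in which a drop splits into two convex drops in finite time. Velocity and pressure stay bounded. The neck closes at the rate $t^2/\log^2|t|$, and its rescaled shape tends to the hairpin of Hauswirth, Hélein and Pacard. The proof represents the neck by a branch point of a conformal map and solves the equations for complex times, where they behave like an elliptic system.

## 1. Introduction

### 1.1. Statement of the problem

An ideal fluid in a bounded domain $\Omega(t)\subset\mathbb R^2$, with irrotational velocity $\mathbf u$ and pressure $p$, obeys

$$
\begin{aligned}
&\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u=-\nabla p+(0,-g),\qquad \operatorname{div}\mathbf u=\operatorname{curl}\mathbf u=0&&\text{in }\Omega(t),\\
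&p=0,\qquad \partial\Omega(t)\text{ moves with the fluid}&&\text{on }\partial\Omega(t).
\end{aligned}\tag{1.1}
$$

Gravity disappears in a freely falling frame. We work in that frame, so the result holds for every $g$.

We ask whether a smooth solution can *pinch off*, that is, whether a neck of fluid can shrink to a point in finite time and leave two drops. Simple stretching is not expected to do this, since a freely stretched sheet thins only like $1/t$. We show that shear across the neck does.

### 1.2. Historical discussion

The local theory of (1.1) rests on the Taylor sign condition $\partial_\nu p<0$; see Wu [17] and Lindblad [13]. Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [2] and Coutand and Shkoller [3] proved that splash singularities form. In a splash the air is pinched, while the velocity and the parametrized surface remain smooth. Corners can persist when they are present initially [12]. Recently, Luo and Yang [15] constructed collapsing cavities, and Carballeira et al. [1] obtained curvature blow-up in the presence of surface tension. Liu and Pego [14] discuss the search for local singularities, including the expected breakup of a dumbbell. To our knowledge, no pinch-off was known for (1.1).

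Our starting point is a steady result. Dávila, del Pino, Musso and Wheeler [4] built overhanging solitary waves by joining a rotating disk to a shear flow through a thin neck. Their model for the neck is the hairpin of [11]:

$$
\Omega^H=\{w+\sin w:\ |\operatorname{Re}w|<\pi/2\},\qquad \psi^H(w+\sin w)=\operatorname{Re}\cos w .
$$

It carries a steady flow $\nabla^\perp\psi^H=(\partial_2\psi^H,-\partial_1\psi^H)$ that connects two opposite streams. In [4] the size of the neck is a small constant fixed by gravity. Here it is an unknown function of time.

### 1.3. Statement of the main result

**Theorem 1.1.** *For every small $t_0>0$, problem (1.1) has a solution on $-t_0\le t<0$, smooth up to the boundary, with $\Omega(t)=-\Omega(t)$ bounded and simply connected. There is a function $\varepsilon(t)$ with*

$$
\frac14\le \varepsilon(t)\,|\log t_0|\,\frac{\log^2|t|}{t^2}\le1
$$

*for which the following hold as $t\uparrow0$.*

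1. *$\overline{\Omega(t)}$ converges in Hausdorff distance to $\overline{\Omega_+}\cup(-\overline{\Omega_+})$. The domain $\Omega_+$ is strictly convex and $C^2$, and the two closed sets meet only at the origin.*
2. *$\varepsilon^{-1}\Omega(t)\to\Omega^H$ and $\mathbf u(\varepsilon y,t)\to-\nabla^\perp\psi^H(y)$ locally uniformly. The neck has width $(2+\pi+o(1))\varepsilon$, and the curvature at its two ends is $-(1+o(1))/\varepsilon$.*
3. *$\mathbf u$ and $p$ remain bounded, and the Taylor sign condition holds for all $t<0$.*

The solution resembles two unit disks sliding past each other. Reversing time gives two touching drops that merge into one smooth drop. We make no claim about stability.

### 1.4. Analogy with bubbling

The hairpin concentrates much as a bubble does in the harmonic map flow. As in the work of Dávila, del Pino and Wei [5], its scale obeys a nonlocal equation with a large logarithm, which fixes the rate.

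The linearization of (1.1) is only weakly hyperbolic, and we avoid energy estimates by using complex time. Along a non-real direction each spatial Fourier mode is damped in proportion to its frequency, so one integration gains one derivative. This idea is close to the abstract Cauchy–Kovalevskaya theorem and to the treatment of vortex sheets by Duchon and Robert [6].

### 1.5. Outline of the paper

Section 2 reduces (1.1) to equations on a disk and derives the rate formally. Section 3 introduces the complex time domain. Section 4 solves the linearized neck problem, and Section 5 estimates the remaining terms. Theorem 1.1 is proved in Section 6.

## 2. Setting up the problem

### 2.1. Equations on the quotient

Write $\zeta=e^{ix}$ on the unit circle. Let $P_{\ge0}$ and $P_{>0}$ be the projections onto the indicated Fourier modes. For $\varepsilon(t)>0$ put

$$
a=e^{-\varepsilon},\qquad B=\frac{\zeta-a}{1-a\zeta}.
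$$

We look for $\varepsilon$ and for functions $v,r$, holomorphic in the unit disk, such that

$$
v_t+Fv_\zeta+r\,\partial_\zeta P_{>0}(v\bar v)=Kv,\qquad r_t+Fr_\zeta-rF_\zeta=Kr,\qquad a_t=F(a).\tag{2.1}
$$

Here

$$
F=ib\zeta-P_{\ge0}(\bar vr)-\zeta^2P_{>0}(v\bar r),\qquad
K=-\frac{(1-a^2)\frac{F-F(a)}{\zeta-a}+F(a)(\zeta+a)}{2(1-a\zeta)},
$$

and the real number $b(t)$ is chosen to make $F(a)$ real. With $K=0$, the first two equations are those of Tanveer [16] and Dyachenko [7]. The term $K$ accounts for the neck.

Let $B^{1/2}$ be defined on the double cover of the disk branched at $a$. This cover is itself a disk. Define on it

$$
z=\int_a^\zeta\frac{d\zeta}{B^{1/2}r},\qquad U=B^{1/2}v .
$$

If $r\ne0$, then $z$ is locally conformal. Both $z$ and $U$ change sign under the deck transformation.

**Proposition 2.1.** *Let $(v,r,\varepsilon)$ be a smooth solution of (2.1), with $r\neq0$ and $z$ injective on the closed cover. Then the image of $z$, with $u_1-iu_2=U$, solves (1.1), and the Taylor sign condition holds.*

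*Proof.* Since $a_t=F(a)$, we have $K=-\frac12(\partial_t+F\partial_\zeta)\log B$. The equation for $r$ therefore says $(z_t+Fz_\zeta)_\zeta=0$. As $z_t+Fz_\zeta$ is odd, it vanishes.

On the circle $|B|=1$, so $\bar U-z_t=z_\zeta(\bar vr+F)$. With $\varphi=P_{<0}(\bar vr)$,

$$
\frac{\bar vr+F}{i\zeta}=b+2\operatorname{Re}\frac{\varphi}{i\zeta}\in\mathbb R .
$$

Thus $\bar U-z_t$ is tangential, which is the kinematic condition.

Let $\Pi$ be holomorphic with $2\operatorname{Re}\Pi=|v|^2=|U|^2$ on the circle. The equation for $v$ says $\partial_tU+\partial_z\Pi=0$ at fixed $z$. This is Euler's equation with $p=\operatorname{Re}\Pi-\frac12|U|^2$. This pressure vanishes on the boundary and is superharmonic and nonconstant, so Hopf's lemma gives the sign condition. ∎

### 2.2. Expansion about a translating disk

Write

$$
v=i(1+v_1),\quad r=1+r_1,\quad b=-1+\beta,\qquad v_1=\zeta^{-1}\mathbf V,\quad r_1=\mathbf V-i\mathbf Y,
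$$

where $\mathbf V$ has modes $n\ge1$, the first of which is $\mathbf V_1$. Then $F=i(1-\zeta)+F_1$ with

$$
\begin{aligned}
F_1&=\mathbf Y+i(1-\zeta)\mathbf V+i\beta\zeta+i(\bar{\mathbf V}_1+\zeta^2\mathbf V_1)+q,\\
q&=iP_{\ge0}(\bar v_1r_1)-i\zeta^2P_{>0}(v_1\bar r_1).
\end{aligned}\tag{2.2}
$$

Note that $\operatorname{Re}q(1)=-\operatorname{Im}(\bar v_1r_1)(1)$. With $D=\partial_t-\partial_x$, the first two equations of (2.1) become

$$
D\mathbf V=\zeta K+Q_1,\qquad D\mathbf Y=1+\zeta\mathbf V_\zeta+i(1-\zeta)K+Q_2,\tag{2.3}
$$

where

$$
\begin{aligned}
Q_1&=-i\mathbf V+\zeta\big[v_1K-(F_1-ir_1)\partial_\zeta v_1+i(1+r_1)\partial_\zeta P_{>0}(v_1\bar v_1)\big],\\
Q_2&=r_1+\mathbf V-\beta-2\mathbf V_1\zeta+i\big[r_1K+q_\zeta+r_1\partial_\zeta F_1-F_1\partial_\zeta r_1\big]-iQ_1 .
\end{aligned}
$$

For $n,m\ge1$ define

$$
N_{nm}=\tfrac12\big(a^{|n-m|}-a^{n+m}\big),\qquad (\mathcal NY)_n=\sum_{m\ge1}N_{nm}Y_m .
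$$

Put $c=-F(a)$. The last equation of (2.1) is then $\varepsilon'=c/a$. Expanding $K$ in powers of $\zeta$ gives

$$
\zeta K=\sum_{n\ge1}\Gamma_n\zeta^n-\frac{c}{2a}\zeta,\qquad \Gamma_n=-(\mathcal NF)_n+c\,a^{n-1}\cosh\varepsilon .\tag{2.4}
$$

### 2.3. Formal derivation of the rate

This subsection is motivation only. Let $L=\log(1/|t|)$. For $1/|t|\ll n\ll1/\varepsilon$, equations (2.3) and (2.4) give $\mathbf Y_n\approx-c/n$. These modes contribute about $-cL$ to $F(a)$. The lower modes remember the history of $c$ and contribute $t\int^tc(t')\,t'^{-2}dt'$.

Suppose that the outer flow contributes $\mu t$, and put $c=t\gamma$. Then $c=-F(a)$ becomes

$$
L\gamma+\int^L\gamma\,dL\approx\mu .
$$

Hence $\gamma$ is proportional to $L^{-2}$, and $\varepsilon$ is proportional to $t^2/L^2$.

## 3. Complex time and the neck operator

We fix a small angle $\theta$ in Lemma 4.2 and then take $t_0$ small. Let $\Sigma$ be the open rhombus with vertices

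$$
0,\qquad -2t_0,\qquad s_\pm=-t_0\pm it_0\tan\theta .
$$

All Fourier coefficients will be holomorphic functions of the time $s\in\Sigma$. Conjugation means $\bar f(s)=\overline{f(\bar s)}$, and Re and Im are understood accordingly. Constants in $\lesssim$ are independent of $t_0$, $s$ and $n$. Put

$$
L=\log\frac1{|s|},\quad L_0=\log\frac1{t_0},\quad \ell=-\log(-s),\quad \mu=L_0^{-2},\quad \varepsilon_0=\frac{\mu L_0s^2}{2\ell^2}.
$$

If $W$ is a function of $|s|$, then $W[\delta]$ denotes its value at $|s|=\delta$.

We call $\varepsilon=\bar\varepsilon$ *admissible* if

$$
|\varepsilon/\varepsilon_0-1|\le\theta/10,\qquad |\varepsilon'|\le|s|L^{C_0},
$$

where $C_0$ is an absolute constant fixed in Section 4.3. Then

$$
|\arg\varepsilon-2\arg(-s)|\le\theta/5,\qquad |s|^3\le|\varepsilon|\le|s|^2,\qquad |\varepsilon'/\varepsilon|\lesssim L^{C_0+3}/|s| .\tag{3.1}
$$

We use the weights

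$$
e_n=\frac1{1+|n||s|^3},\qquad \tau_n=\frac1{|n|+1/t_0},\qquad \delta_n=|s|+\tau_n,\qquad \rho_n=|s|+\frac1{1+|n|}.
$$

On mode $n$ the operator $D$ acts as $D_n=\partial_s-in$. Define

$$
D_n^{-1}f(s)=\int^se^{in(s-s')}f(s')\,ds' ,
$$

along the segment that starts at $s_-$ if $n>0$, at $s_+$ if $n<0$, and at $0$ if $n=0$. On this segment $|e^{in(s-s')}|\le e^{-|n||s-s'|\sin\theta}$. Consequently

$$
|f|\le w_n\quad\Longrightarrow\quad|D_n^{-1}f|\lesssim\tau_nw_n\tag{3.2}
$$

for every weight with $w_n(s')\lesssim(1+|s-s'|/\tau_n)^Cw_n(s)$. Products of powers of $e_n$, $\rho_n$, $\delta_n$ and $L[\delta_n]$ have this property.

**Lemma 3.1.** *Let $\varepsilon$ be admissible.*

*(a) $\sum_m|N_{nm}|/m\le(\frac12+\frac1e)|\varepsilon|/\operatorname{Re}\varepsilon<\frac9{10}$.*

*(b) If $|Y_m|\le e_m^j/(m+R)$ with $R\ge0$ and $0\le j\le3$, then*

$$
|(\mathcal NY)_n|\lesssim e_n^j\min\Big\{|\varepsilon n|^{1/2},\frac1{1+|\varepsilon|(n+R)}\Big\}\lesssim e_n^{j+1}.
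$$

*The same holds for $\varepsilon\partial_\varepsilon\mathcal N$.*

*(c) If $|Y_m|\le e_m^2/m^2$, then $|(\mathcal NY)_n|\lesssim|\varepsilon|Le_n^3$.*

*(d) If $|Y_m|\le\rho_m^{19/20}e_m^2/m$, then*

$$
|(\mathcal NY)_{n+1}-(\mathcal NY)_n|\lesssim|s|^{19/20}e_n^2/n,\qquad |(\mathcal N((1-\zeta)Y))_n|\lesssim|\varepsilon|e_n^3 .
$$

*Proof.* We have $N_{nm}=a^{\max(n,m)}\sinh(\varepsilon\min(n,m))$. Since $|\sinh\xi|\le|\xi|\sinh(\operatorname{Re}\xi)/\operatorname{Re}\xi$, part (a) reduces to real $\varepsilon$. Put $k=\varepsilon n$. The terms $m\le n$ sum to at most $e^{-k}\sinh k\le\frac12$. The others sum to at most

$$
\sinh k\int_k^\infty\frac{e^{-y}}y\,dy\le e^{-k}\sinh k\,\log\Big(1+\frac1k\Big)\le\frac k{1+k}\log\Big(1+\frac1k\Big)\le\frac1e .
$$

For the other parts put $\chi_{nm}=e^{-|\varepsilon||n-m|/2}$. Then

$$
\begin{aligned}
|N_{nm}|+|\varepsilon\partial_\varepsilon N_{nm}|&\lesssim\chi_{nm}\min(1,|\varepsilon|m,|\varepsilon|n),\\
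|N_{n+1,m}-N_{nm}|&\lesssim|\varepsilon|\chi_{nm}\big(\min(1,|\varepsilon|m)+\mathbf 1_{m>n}\big).
\end{aligned}
$$

Moreover $e_m\lesssim(1+|\varepsilon||n-m|)e_n$, because $|s|^3\le|\varepsilon|$. Summing these bounds gives (b), (c) and the first estimate in (d). For the second, sum by parts and use the symmetry of $N_{nm}$. ∎

## 4. The linearized equation

To treat real parts we use both signs of $n$, with $\mathcal N$ acting separately on each sign. We consider, for $n\ne0$,

$$
\begin{gathered}
D_nV_n=\Gamma_n,\qquad D_nY_n=|n|V_n,\\
\Gamma_n+(\mathcal NY)_n-c\,a^{|n|}=S_n,\qquad c+J(Y)=h,
\end{gathered}\tag{4.1}
$$

where

$$
J(Y)=\frac12\sum_{n\ne0}\big(a^{|n|}Y_n(s)-Y_n(0)\big).
$$

Let $\omega=(L_0/L)^{3/2}$. For $h=h_1s+\tilde h$ with $h_1$ constant, put

$$
\|(S,h)\|_*=|h_1|+\sup\frac{|\tilde h|}{|s|\omega}+\sup\frac{L^2|S_n|}{|s|\omega e_n^3}.
$$

We also set

$$
W=(\log L_0)L_0/L^2,\qquad W_1=\omega L^{-2}\log L .
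$$

**Proposition 4.1.** *Let $\varepsilon$ be admissible and $A=\|(S,h)\|_*<\infty$. Then (4.1) has a solution with*

$$
|c|+e_n^{-3}|\Gamma_n|\lesssim A|s|L^{C_0},\qquad |V_n|+|Y_n|\lesssim A\tau_n\delta_nL[\delta_n]^{C_0}e_n^2,\tag{4.2}
$$

$$
|V_n|+|Y_n|\lesssim A\tau_n\delta_nW[\delta_n]e_n^2\qquad\text{for real }s\in[-t_0,0),\tag{4.3}
$$

$$
\Big|\int_0^sc+\frac{h_1L_0s^2}{2\ell^2}\Big|\lesssim\Big(L_0^{-1/3}|h_1|+\|(S,\tilde h)\|_*\log L_0\Big)\frac{L_0|s|^2}{L^2}.\tag{4.4}
$$

*If $h=\bar h$ and $S_{-n}=\bar S_n$, the solution can be taken with the same symmetry.*

We split the data according to their frequency in time. At high frequencies we freeze $\varepsilon$. At low frequencies we follow Section 2.3.

### 4.1. The frozen problem

**Lemma 4.2.** *The angle $\theta$ can be chosen so that the following holds for small $t_0$. Let $s\in\partial\Sigma$ have outward unit normal $\nu$, let $\lambda\in\bar\nu\,\mathbb R_+$ with $|\lambda|\ge1$, and let $\varepsilon=\varepsilon(s)$. For $S\in\ell^\infty$ and $h\in\mathbb C$, the system*

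$$
Y_n=\frac{|n|\Gamma_n}{(\lambda-in)^2},\qquad \Gamma_n+(\mathcal NY)_n-ca^{|n|}=S_n,\qquad c+\frac12\sum_{n\ne0}a^{|n|}Y_n=h\tag{4.5}
$$

*has a unique bounded solution, and $\|\Gamma\|_\infty+|c|\lesssim L\|S\|_\infty+|h|$.*

*Proof.* The system is a compact perturbation of the identity, so the estimate suffices. Note that $|\lambda-in|\gtrsim|\lambda|+|n|$.

*Step 1: extreme values of $|\varepsilon\lambda|$.* If $|\varepsilon\lambda|$ is large, both sums involving $Y$ are $O(\|\Gamma\|_\infty/|\varepsilon\lambda|)$, and the estimate follows.

If $|\varepsilon\lambda|$ is small, write

$$
Y_n=-\Gamma_n/|n|+O\big(\|\Gamma\|_\infty\min(|n|^{-1},|\lambda|n^{-2})\big).
$$

The operator $\mathcal N$ maps the error to $O(|\varepsilon\lambda|^{1/2}\|\Gamma\|_\infty)$. Lemma 3.1(a) then gives $\|\Gamma\|_\infty\lesssim|c|+\|S\|_\infty$. By Lemma 3.1(b),

$$
\Gamma_n=ca^{|n|}+S_n+O(|\varepsilon n|^{1/2}\|\Gamma\|_\infty).
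$$

The last equation of (4.5) becomes $c\log|\varepsilon\lambda|+O(|c|+L\|S\|_\infty)=h$, and the estimate follows again.

*Step 2: the limit problem.* Put $k=\varepsilon|n|$ and $k_0=\pm i\varepsilon\lambda$, with $\operatorname{Re}k_0>0$. The sums in (4.5) are Riemann sums for integrals along the ray $\arg k=\varphi:=\arg\varepsilon$. The kernel $N$ becomes the Dirichlet Green function of $1-\partial_k^2$. With zero data, the resulting integral equations are equivalent to

$$
\Gamma_\pm''=\Gamma_\pm-\frac{k\,\Gamma_\pm}{(k\mp k_0)^2},\qquad \Gamma_+(0)=\Gamma_-(0)=c,\qquad \Gamma_+'(0)+\Gamma_-'(0)=0,\tag{4.6}
$$

for functions bounded on the ray.

Each equation has a solution $\chi_\pm\sim k^{1/2}e^{-k}$ as $k\to\infty$ in $|\arg k|<\pi/2$. It depends holomorphically on $k_0$, and every bounded solution is a multiple of it. Hence (4.6) has a nonzero solution exactly when $(\chi_+\chi_-)'(0)=0$.

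This number is unchanged if the ray is rotated without crossing $k_0$. For $|\arg k_0|\le\pi/16$ it therefore equals one of two holomorphic functions of $k_0$, computed on the rays $\varphi=\pm\pi/8$. Step 1 applies to the integral equations on these two rays, because $\frac12+\frac1e<\cos\frac\pi8$. So neither function vanishes for small or large $|k_0|$, and each has finitely many zeros in the sector. Choose $\theta<\pi/64$ so that no zero has $0<|\arg k_0|\le4\theta$.

*Step 3: intermediate values.* On the upper right side of $\Sigma$ we have $|\varphi+2\theta|\le\theta/5$ and $\arg k_0=\varphi+\theta$. On the upper left side, $-11\theta/5\le\varphi\le\theta/5$ and $\arg k_0=\varphi-\theta$. The lower sides are symmetric. In all cases

$$
4\theta/5\le|\arg k_0|\le16\theta/5 .
$$

Suppose that the estimate fails along a sequence with $t_0\to0$, and normalize $\|\Gamma\|_\infty+|c|=1$. By Step 1 we may assume that $k_0$ converges to a nonzero limit. The kernel bounds in Lemma 3.1 show that $\Gamma-S$ is equicontinuous in $k$ and decays uniformly at infinity. A subsequence converges uniformly to a nonzero solution of (4.6). This contradicts the choice of $\theta$. ∎

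### 4.2. Correcting approximate solutions

Let $C_2$ be a large constant, fixed in Section 4.3. Put

$$
\Lambda=\frac{L^{C_2}}{|s|},\qquad M=\frac{\ell^{C_2+10}}{-s},\qquad m_n=\frac{|M|}{|n|+|M|}.
$$

The next lemma removes errors from the two differential equations in (4.1).

**Lemma 4.3.** *Suppose that $|c|\lesssim|s|W$ and*

$$
|E^1_n|+|E^2_n|\lesssim|s|Wm_ne_n^2,\qquad |E^1_n-c|+|E^2_n|\lesssim|s|W_1(1+|ns|).
$$

*Let $V_n=D_n^{-1}E_n^1$ and $Y_n=D_n^{-1}(|n|V_n+E_n^2)$. Then $|V_n|+|Y_n|\lesssim\tau_n\delta_nW[\delta_n]e_n^2$ and*

$$
\Big\|\Big(\mathcal NY,\ J(Y)-s\int_{-t_0}^s\frac{c(s')}{s'^2}\,ds'\Big)\Big\|_*\lesssim L_0^{-1/2}.
$$

*Proof.* By (3.2),

$$
|V_n|+|Y_n|\lesssim\tau_n\delta_n(Wm_n)[\delta_n]\,e_n^2\lesssim L^{C_2+10}e_n^2/n^2 .
$$

Lemma 3.1(c) gives $|(\mathcal NY)_n|\lesssim|s|^{3/2}e_n^3$.

The modes $|n|>1/|s|$ contribute $O(|s|W\log L)$ to $J(Y)$. For the other modes, the equations give

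$$
Y_n(s)-Y_n(0)-sY_n'(0)=O\big(|s|^2W[\tau_n]\big),
$$

and replacing $a^{|n|}$ by $1$ costs $O(|\varepsilon|L)$ in total. Thus

$$
J(Y)=\frac s2\sum_{0<|n|\le1/|s|}Y_n'(0)+O(|s|W\log L).
$$

For $n>0$,

$$
Y_n'(0)=\int_{s_-}^0n(1-ins')e^{-ins'}c(s')\,ds'+b_n,\qquad |b_n|\lesssim n\tau_n^2W_1[\tau_n].
$$

We have $\sum|b_n|\lesssim L_0^{-1}\log L_0$. The part of this sum with $n>1/|s|$ is $O(\omega L^{-1}\log L)$.

On the path of integration,

$$
\sum_{n\ge1}n(1-ins')e^{-ins'}=s'^{-2}+O(1).
$$

Where $|s'|\ge|s|$, truncating this sum at $n\le1/|s|$ changes it by $O(|s|^{-2}e^{-\kappa|s'/s|})$ for some $\kappa>0$. Where $|s'|\le|s|$, the truncated sum is $O(|s|^{-2})$. Integrating against $c$ gives

$$
\int_{-t_0}^s\frac{c}{s'^2}\,ds'+\text{const}+O(W),
$$

where the constant is $O(W[t_0])$. The negative modes give the same expression. Since $W\log L\lesssim\omega L_0^{-1}\log^2L_0$, the lemma follows. ∎

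### 4.3. High frequencies

In Sections 4.3 and 4.4 we assume $A\le1$. Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put $\Phi(s,s')=(4ss'/(s+s')^2)^{50}$. For a symbol $m(s',\lambda)$ define

$$
\operatorname{Op}(m)(s)=\frac1{2\pi i}\oint_{\partial\Sigma}\Phi(s,s')\int_0^{\bar\nu\infty}e^{\lambda(s-s')}\chi\Big(\frac{|\lambda|}{\Lambda(s')}\Big)m(s',\lambda)\,d\lambda\,ds' .
$$

This function is holomorphic in $\Sigma$. The factor $\Phi$ absorbs all the powers of $|s/s'|^{\pm1}$ that arise in comparing weights at $s$ and $s'$.

The full integral $\int_0^{\bar\nu\infty}e^{\lambda(s-s')}d\lambda$ equals $(s'-s)^{-1}$. By Cauchy's formula, for bounded holomorphic $f$ the function $\mathcal Pf=f-\operatorname{Op}(f(s'))$ is given by the same integral with $1-\chi$ in place of $\chi$. Its kernel is $O(\Lambda(1+\Lambda|s-s'|)^{-1})$. The $s$-derivative of the inner integral is $O(\Lambda^2(1+\Lambda|s-s'|)^{-2})$. Hence

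$$
|f|\le w\quad\Longrightarrow\quad|\mathcal Pf|+\Lambda^{-1}|\partial_s\mathcal Pf|\lesssim w\log L\tag{4.7}
$$

for the weights $w$ used here.

Suppose next that $|\lambda^j\partial_\lambda^jm|\le(1+|\lambda|/\Lambda_1)^{-1}$ for $j\le3$. Integration by parts bounds the part of the inner integral with $|\lambda|\sim2^i$ by

$$
2^i(1+2^i/\Lambda_1)^{-1}(1+2^i|s-s'|)^{-3}.
$$

Summation over $2^i\gtrsim\Lambda$ gives three bounds for $\operatorname{Op}(m)$:

- **(i)** It is $O(\log(2+\Lambda_1/\Lambda))$.
- **(ii)** With an extra factor $O(|s-s'|)$ in the integrand it is $O(1/\Lambda)$, even if $\Lambda_1=\infty$.
- **(iii)** For real $s\in[-t_0,0)$ it is $O(L^{-2C_2})$, because then $|s-s'|\gtrsim|s|$.

Now solve (4.5) at each $(s',\lambda)$ with the boundary values $(S(s'),\tilde h(s'))$ as data. Call the solution $(\hat c,\hat\Gamma,\hat Y)$, and put $\hat V_n=\hat\Gamma_n/(\lambda-in)$.

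Differentiate (4.5) in $\lambda$, use Lemma 4.2, and apply Lemma 3.1(b) repeatedly to recover the decay in $n$. With an absolute constant $C$, this gives

$$
|\hat c-\tilde h|+e_n^{-3}\big|\hat\Gamma_n-S_n-\tilde ha^{|n|}\big|\lesssim\frac{|s'|L^C}{1+|\varepsilon\lambda|},\qquad |\hat V_n|+|\hat Y_n|\lesssim\frac{|s'|L^Ce_n^3}{|n|+|\lambda|}.
$$

The same bounds hold after applying $\lambda^j\partial_\lambda^j$ with $j\le3$.

Define $(c,\Gamma,V,Y)=\operatorname{Op}(\hat c,\hat\Gamma,\hat V,\hat Y)$. We use (4.7) for the terms independent of $\lambda$, and (i) for the others. Since $e_n\log(2+|n|/\Lambda)\lesssim L$, we obtain

$$
|c|+e_n^{-3}|\Gamma_n|\lesssim|s|L^{C_0},\qquad |V_n|+|Y_n|\lesssim\frac{|s|L^{C_0}e_n^2}{|n|+\Lambda}.
$$

The exponent $C_0$ depends neither on $C_2$ nor on the bound for $\varepsilon'$. This fixes $C_0$. We take $C_2$ much larger than $C_0$.

By (iii), $V$ and $Y$ satisfy (4.3). Applying (i) to $\hat c/\lambda$ and integrating by parts in $s$ gives $\int_0^sc=O(|s|^2L^{-10})$.

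There are two sources of error in (4.1).

First, the algebraic equations contain $\varepsilon(s)$ in place of $\varepsilon(s')$. By (3.1), Lemma 3.1(b) and (ii), they hold with right sides $(S-\mathcal PS,\ \tilde h-\mathcal P\tilde h)$, up to errors $O(|s|L^{-10}e_n^3)$ and $O(|s|L^{-10})$.

Second, the differential equations fail only through $\partial_s\Phi=O(|\Phi/s|)$. The errors $E^1_n=\Gamma_n-D_nV_n$ and $E_n^2=|n|V_n-D_nY_n$ are $O(|s|L^{-10}m_ne_n^2)$. We remove them by adding the correction of Lemma 4.3, with $0$ in place of $c$.

We have now solved (4.1) for the data $(S-\mathcal PS,\ \tilde h-\mathcal P\tilde h)$, up to an error in the data of norm $O(L_0^{-1/2})$.

### 4.4. Low frequencies

It remains to treat the data $S^{\rm lo}=\mathcal PS$ and $h^{\rm lo}=h_1s+\mathcal P\tilde h$. Put $\eta=h^{\rm lo}/s$ and define

$$
c=s\gamma,\qquad \gamma=-\frac\eta\ell+\frac1{\ell^2}\int_{L_0}^\ell\eta\,d\ell .
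$$

Then

$$
-c\ell+s\int_{-t_0}^s\frac{c}{s'^2}\,ds'=-s\Big(\ell\gamma+\int_{L_0}^\ell\gamma\,d\ell\Big)=h^{\rm lo}.\tag{4.8}
$$

By (4.7),

$$
\gamma=-h_1L_0/\ell^2+O\big(W\|(S,\tilde h)\|_*\big),\qquad |c|+\Lambda^{-1}|c'|\lesssim|s|W.\tag{4.9}
$$

Next let

$$
V_n=\frac{i\operatorname{sgn}(n)\Gamma_n}{|n|+M},\qquad Y_n=-\frac{\Gamma_n}{|n|+M},
$$

and solve $\Gamma_n+(\mathcal NY)_n=ca^{|n|}+S_n^{\rm lo}$. Since $\operatorname{Re}M>0$, Lemma 3.1(a) allows us to do this by a Neumann series. Lemma 3.1(b) and (3.1) give

$$
|\Gamma_n|+\Lambda^{-1}|\Gamma_n'|\lesssim|s|We_n^3,\qquad \Gamma_n=ca^{|n|}+S_n^{\rm lo}+O(|s|W|\varepsilon n|^{1/2}).
$$

Since $\log(1/|\varepsilon M|)=L+O(\log L)$, it follows that

$$
c+J(Y)=-c\ell+O(|s|W\log L+|s|LW_1).\tag{4.10}
$$

The errors in the differential equations are

$$
E_n^1=\frac{M\Gamma_n}{|n|+M}-V_n',\qquad E_n^2=-Y_n' .
$$

They satisfy the hypotheses of Lemma 4.3 with this $c$, because $\Lambda/|M|\approx L^{-10}$. Add the correction from that lemma. By (4.8) and (4.10), we have solved (4.1) for $(S^{\rm lo},h^{\rm lo})$, up to an error in the data of norm $O(L_0^{-1/2})$. Both (4.2) and (4.3) hold for this solution.

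### 4.5. Proof of Proposition 4.1

Adding the two constructions gives an approximate solution that depends linearly on the data. It satisfies the differential equations exactly and leaves an error in the data of norm $O(L_0^{-1/2}A)$. Iterating and summing gives an exact solution with (4.2) and (4.3).

Estimate (4.4) follows from (4.9) and the bound for $\int c$ in Section 4.3. The later iterates contribute $O(AL_0^{-1/2}|s|^2W)$ to the integral. To obtain the symmetry, average the solution with its conjugate. ∎

## 5. Estimate of the error

### 5.1. The ansatz

Let $\mathcal K$ be the set of tuples $X=(\varepsilon,c,\Gamma,V,Y,f^1,f^2)$, holomorphic on $\Sigma$, with $\varepsilon$ admissible, $c=\bar c$, and the following properties. The sequence $f^2$ is indexed by $n\ge0$ and the others by $n\ge1$. We extend $\Gamma,V,Y$ to $n<0$ by conjugation.

$$
\begin{gathered}
D_nV_n=\Gamma_n,\qquad D_nY_n=nV_n,\\
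|c|+e_n^{-3}|\Gamma_n|\le|s|L^{C_0},\qquad |V_n|+|Y_n|\le\tau_n\delta_nL[\delta_n]^{C_0}e_n^2,
\end{gathered}\tag{5.1}
$$

$$
|V_n|+|Y_n|\le L_0^{-3/4}\tau_n\delta_nL[\delta_n]^{-2}e_n^2\qquad\text{for }s\in[-t_0,0),\tag{5.2}
$$

$$
|\Gamma_{n+1}-\Gamma_n|\le C_1|s|^{19/20}e_n^2/n,\tag{5.3}
$$

$$
|f_n^j|\le t_0^{1/20}\rho_n^{3/2}e_n^2,\qquad |f^j_n(s)-f^j_n(0)|\le t_0^{1/20}|s|^{1/2}.\tag{5.4}
$$

The constant $C_1$ is chosen in Section 6.1.

We add an explicit straining flow. It reduces the coefficient $1$ in (2.3) to an effective coefficient $\mu$ at the neck, without changing the final shape. This is what will keep the two drops convex. Put $T=t_0^{9/10}$ and

$$
V_n^*=\nu_ne^{ins},\qquad Y_n^*=(ns-i)\nu_ne^{ins},\qquad \nu_n=-\nu T^2e^{-nT},
$$

where $\nu\approx\frac12$ is determined by $2\sum n\nu_n=\mu-1$. Then $D_nV_n^*=0$ and $D_nY^*_n=nV_n^*$. Moreover

$$
s+\sum_{n\ge1}\big(a^nY_n^*(s)-Y_n^*(0)\big)=\mu s+O(|s|^2/T).\tag{5.5}
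$$

Let $(V^\sharp,Y^\sharp)$ solve

$$
DV^\sharp=f^1,\qquad DY^\sharp=\zeta V^\sharp_\zeta+f^2 .
$$

We use $D_n^{-1}$ on each mode. We add a multiple of $e^{is}\zeta$ to $V^\sharp$ and a constant to $Y^\sharp$, so that both vanish at $(\zeta,s)=(1,0)$. By (3.2),

$$
|V_n^\sharp|+|Y_n^\sharp|\lesssim t_0^{1/20}\tau_n\rho_n^{3/2}e_n^2 .\tag{5.6}
$$

Finally, with $\kappa=\sum_{n\ge1}(V_n+V_n^*)(0)=O(T)$, set

$$
\begin{aligned}
\mathbf V&=\sum_{n\ge1}(V_n+V_n^*)\zeta^n-\kappa\zeta+V^\sharp,\\
\mathbf Y&=s+\sum_{n\ge1}\big[(Y_n+Y_n^*)\zeta^n-(Y_n+Y_n^*)(0)\big]+Y^\sharp .
\end{aligned}
$$

Both vanish at $(1,0)$. Define $F$ by (2.2), with $\beta=\bar\beta$ chosen so that $\operatorname{Im}F(a)=0$. Define $K$ by the first formula in (2.4). Put

$$
\begin{gathered}
\hat f^1=Q_1-\Big(i\kappa+\frac c{2a}\Big)\zeta,\qquad \hat f^2=Q_2+i(1-\zeta)K-\kappa\zeta,\\
S_n=-(\mathcal N(F-Y))_n+ca^n(a^{-1}\cosh\varepsilon-1),\qquad h=J(Y)-F(a).
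\end{gathered}
$$

These definitions give a solution of (2.1) as soon as

$$
f^j=\hat f^j,\qquad (c,\Gamma,V,Y)\text{ solves (4.1) with these }S,h,\qquad \varepsilon'=c/a .\tag{5.7}
$$

Indeed, the first condition is (2.3). The second gives $c=-F(a)$ and the second formula in (2.4).

**Proposition 5.1.** *For $X\in\mathcal K$, the functions $\hat f^j$ satisfy (5.4), and*

$$
|S_n|\lesssim|s|^{3/2}e_n^3,\qquad h=\big(-\mu+O(t_0^{1/20})\big)s+O(|s|^{11/10}),
$$

*where the coefficient of $s$ is constant. Also $|F_n|\lesssim\rho_n^{19/20}e_n^2/n$ for $n\ge1$, with a constant independent of $C_1$.*

### 5.2. Products

Let $\sigma_n=(|n|+1/T)^{-1}$. We use three classes of two-sided Fourier series, with bounds uniform in $t_0$.

- $u\in\mathcal U$ if $|u_n|\lesssim\sigma_n\rho_n^{19/20}e_n^2$ and
$$\sum_n|u_n(s)-u_n(0)|+\sup_n|n||u_n(s)-u_n(0)|\lesssim|s|^{9/10}.$$
We write $u\in\mathcal U_0$ if also $u(1,0)=0$.
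- $f\in\mathcal S$ if $|f_n|\lesssim t_0^{1/10}\rho_n^{3/2}e_n^2$ and $|f_n(s)-f_n(0)|\lesssim|s|^{9/10}$.
- $f\in\mathcal D$ if $|f_n(s)-f_n(0)|\lesssim|s|^{9/10}$ and $f=f'+f''$, where $|f_n'|\lesssim\rho_n^{19/20}e_n^2$, $|f_n''|\lesssim\rho_n^{3/2}e_n^2$, and
$$|f'_{n+1}-f_n'|\lesssim\rho_n^{19/20}e_n^2/|n|\quad\text{whenever }\rho_n\le4t_0^{5/4}.$$

**Lemma 5.2.** *The class $\mathcal U$ is closed under products, $\mathcal U\subset\mathcal S\subset\mathcal D$, and $\mathcal U_0\cdot\mathcal D\subset\mathcal S$.*

*Proof.* For $u\in\mathcal U$,

$$
\sum_{|m|\ge|n|/2}|u_m|\lesssim\min(T,\rho_n)^{9/10}.\tag{5.8}
$$

In particular $\sum|u_m|\lesssim T^{9/10}$. In a convolution one index is at least $|n|/2$ in size, so $\mathcal U$ is closed under products. The inclusions follow from $\sigma_n\rho_n^{-11/20}\lesssim T^{9/20}$. The bounds on differences in time follow from the product rule.

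It remains to bound $\sum_mu_mf_{n-m}$ for $u\in\mathcal U_0$ and $f\in\mathcal D$. Below we omit the common factor $e_n^2$.

The terms with $|n-m|\le|n|/2$ contribute at most

$$
\sigma_n(1+|n|)\rho_n^{19/10}\lesssim T^{2/5}\rho_n^{3/2}.
$$

By (5.8), the terms with both $|m|$ and $|n-m|$ at least $|n|/2$ contribute at most $T^{7/20}\rho_n^{3/2}$.

Now let $|m|\le|n|/2$. The part $f''$ contributes $T^{9/10}\rho_n^{3/2}$. The part $f'$ contributes $T^{9/10}\rho_n^{19/20}$, which is at most $t_0^{1/10}\rho_n^{3/2}$ if $\rho_n\ge t_0^{5/4}$. If $\rho_n<t_0^{5/4}$, write

$$
\sum u_mf'_{n-m}=f_n'\sum u_m+\sum u_m(f'_{n-m}-f_n').
$$

Since $u(1,0)=0$, (5.8) gives $|\sum_{|m|\le|n|/2}u_m|\lesssim\rho_n^{9/10}$. Also $\sum_{|m|\le|n|/2}|mu_m|\lesssim|n|\rho_n^{19/20}$. The total is $O(\rho_n^{37/20})$, which suffices. ∎

### 5.3. Proof of Proposition 5.1

*The fields.* By (5.1), (5.6) and the explicit formulas, the modes of $\mathbf V$ and $\mathbf Y$ are $O(\sigma_n\rho_n^{19/20}e_n^2)$. By their equations, the $s$-derivatives of these modes are $O(\rho_n^{19/20})$. Splitting sums at $n=1/|s|$ shows that $\mathbf V,\mathbf Y\in\mathcal U_0$. Hence $v_1,r_1\in\mathcal U_0$ and $q\in\mathcal U$.

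For $u\in\mathcal U$ we have $u(a,s)-u(1,0)=O(|s|^{9/10})$. Therefore $\beta(s)-\beta(0)=O(|s|^{9/10})$. Also $\beta(0)=-2\operatorname{Re}\mathbf V_1(0)-\operatorname{Im}q(1,0)=O(T)$. Thus $F_1\in\mathcal U$, which gives the bound on $F_n$ without using (5.3). The choice of $\beta$ gives $\operatorname{Im}F_1(1,0)=0$, and the formula for $\operatorname{Re}q(1)$ gives $\operatorname{Re}F_1(1,0)=0$. So $F_1\in\mathcal U_0$.

*Their derivatives.* By (5.1) and (5.3), $K\in\mathcal D$ and $(1-\zeta)K\in\mathcal S$. The difference $d_n=V_{n+1}-V_n$ solves

$$
D_nd_n=\Gamma_{n+1}-\Gamma_n+iV_{n+1}.
$$

Integrating from $s_-$ and using (3.2),

$$
|d_n|\lesssim\rho_n^{19/20}e_n^2/n^2+e^{-n|s-s_-|\sin\theta}.
$$

If $\rho_n\le4t_0^{5/4}$, then $n|s-s_-|\gtrsim n^{1/5}$, and the exponential is negligible. The same argument applies in turn to $Y$, $V^*$ and $Y^*$. Together with (5.6), this shows that $\partial_x\mathbf V$ and $\partial_x\mathbf Y$ belong to $\mathcal D$.

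Lemma 5.2 now gives $q_\zeta\in\mathcal S$, then $\partial_\zeta F_1\in\mathcal D$, and then $\hat f^j\in\mathcal S$. This implies (5.4).

*The term $S$.* Apart from $i(1-\zeta)\mathbf V$, the modes $m\ge1$ of $F-Y$ are $O((|s|^{3/2}/m+m^{-2})e_m^2)$. Parts (b), (c) and (d) of Lemma 3.1 give the bound on $S$.

*The term $h$.* By (2.2) and (5.5),

$$
-h=\mu s+\operatorname{Re}Y^\sharp(a)+\operatorname{Re}q(a)+O(|s|^{11/10}).
$$

Since $q_\zeta\in\mathcal S$, we have $q(a)-q(1)=O(|s|^{3/2}L)$. Also $\operatorname{Re}q(1)=O(|s|^{9/5})$. In the same way, $Y^\sharp(a)-Y^\sharp(1)=O(|s|^{3/2}L)$.

The equations and (5.4) give

$$
|\partial_sY_n^\sharp|\lesssim t_0^{1/20}\rho_n^{3/2},\qquad |\partial_sY_n^\sharp(s)-\partial_sY_n^\sharp(0)|\lesssim|s|^{1/2}.
$$

Use the second bound for $n\le|s|^{-1/3}$, the first for $|s|^{-1/3}<n\le1/|s|$, and (5.6) for larger $n$. This yields

$$
Y^\sharp(1,s)=s\sum_n\partial_sY_n^\sharp(0)+O(|s|^{7/6}),
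$$

and the sum is $O(t_0^{1/20})$. ∎

## 6. Proof of Theorem 1.1

### 6.1. Existence of a fixed point

We use the Fan–Glicksberg theorem [8, 9]. It states that a set-valued map of a nonempty compact convex subset of a locally convex Hausdorff space into itself has a fixed point, provided that its graph is closed and its values are nonempty and convex.

Give $\mathcal K$ the topology of locally uniform convergence of each coefficient. It is convex and contains $(\varepsilon_0,0,\dots,0)$. It is compact by Montel's theorem.

For $X\in\mathcal K$, let $\mathcal F(X)$ consist of all $\tilde X\in\mathcal K$ such that:

- $\tilde f^j=\hat f^j(X)$;
- $(\tilde c,\tilde\Gamma,\tilde V,\tilde Y)$ solves (4.1) with the $\varepsilon$, $S$ and $h$ of $X$;
- $\tilde\varepsilon'=\tilde c/a$.

These conditions are affine in $\tilde X$, so $\mathcal F(X)$ is convex. The graph is closed by dominated convergence. Values at $s=0$ pass to the limit because of the uniform Hölder bounds there.

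To see that $\mathcal F(X)$ is nonempty, note that Proposition 5.1 gives

$$
h_1=-\mu+O(t_0^{1/20}),\qquad \|(S,\tilde h)\|_*\lesssim t_0^{1/20}.
$$

Apply Proposition 4.1, with $A\lesssim L_0^{-2}$. Then (4.2) and (4.3) imply (5.1) and (5.2). By (4.2) and (4.4), the function $\tilde\varepsilon=\int_0^s\tilde c/a$ is admissible. Finally,

$$
\tilde\Gamma_n=-(\mathcal N(\tilde Y+F-Y))_n+O(|s|L^{C_0})\,a^n,
$$

where the coefficient of $a^n$ does not depend on $n$. Lemma 3.1(d) gives (5.3) with a constant independent of $C_1$, and we take $C_1$ to be that constant.

A fixed point of $\mathcal F$ satisfies (5.7), so it solves (2.1).

### 6.2. Regularity

Let $A^k$ be the space with norm $\sum(1+|n|)^k|u_n|$. The function $u=(\mathbf V,\mathbf Y)$ is holomorphic on $\Sigma$ with values in $A^1$. Suppose that this holds for $A^k$. Then $\partial_su$ and $K$ also take values in $A^k$.

Let $\|\cdot\|_R$ be the norm with weight $(1+|n|)^{k-1}\min(1+|n|,R)$. Splitting the convolution according to whether $|m|/|n|$ is small gives

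$$
\|ff'\|_R\le2\|f\|_{A^0}\|f'\|_R+C_k\|f\|_R\|f'\|_{A^0}.
$$

Each term of $Q_1$ and $Q_2$ contains at most one derivative, and that derivative is multiplied by a factor of size $O(T^{9/10})$ in $A^0$. Solving (2.3) first for $\partial_x\mathbf V$ and then for $\partial_x\mathbf Y$ gives

$$
\|\partial_xu\|_R\le CT^{9/10}\|\partial_xu\|_R+C' .
$$

Here $C$ is independent of $k$, while $C'$ is independent of $R$ and locally bounded in $s$. Letting $R\to\infty$ shows that $u$ takes values in $A^{k+1}$. By induction, the solution is smooth for real $t\in[-t_0,0)$.

### 6.3. Avoiding self-intersection

Let $t\in[-t_0,0)$. Then $|r-1|\lesssim T^{9/10}$, so $r\ne0$. We estimate the modes $r_n$ of $r=1+\mathbf V-i\mathbf Y$.

The straining flow contributes $V_n^*-iY_n^*=-int\,\nu_ne^{int}$, and the sum of $n$ times the absolute values of these terms is $O(|t|/T)$. Combining this with (5.2) and (5.6), and treating the straining flow as part of the low modes, we get for $y>0$

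$$
|r(e^{\pm iy})-r(1)|\lesssim L_0^{-1}y+L_0^{-3/4}\frac{|t|}L\lesssim L_0^{-1/4}(y+\sqrt\varepsilon).\tag{6.1}
$$

The term in $y$ comes from the modes $n\le1/|t|$, and the other term from the modes $n>1/|t|$.

Take the branch with $B^{1/2}(1)=1$, and put $\gamma(x)=r(1)z(e^{ix})$ for $x\in\mathbb R/4\pi\mathbb Z$. Then $\gamma(x+2\pi)=-\gamma(x)$. For $0<y\le\pi$,

$$
\frac d{dy}\gamma(\pm y)=e^{\pm i(y+\alpha(y))}\frac{r(1)}{r(e^{\pm iy})},\qquad \alpha(y)=\arctan\Big(\tanh\frac\varepsilon2\cot\frac y2\Big).\tag{6.2}
$$

Integrating $z_\zeta$ from $a$ to $1$ shows that $\gamma(0)/\varepsilon$ is close to $1+\pi/2$.

For $0<y\le1$ we have $y+\sqrt\varepsilon\lesssim y+\alpha(y)\le\pi/2$. By (6.1), the last factor in (6.2) changes the direction by less than $\frac12(y+\alpha(y))$. Hence $\operatorname{Im}\gamma(y)$ is strictly increasing and $\operatorname{Im}\gamma(-y)$ is strictly decreasing. So $\gamma|_{[-1,1]}$ is a simple arc.

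The derivative of $\operatorname{Re}\gamma(\pm y)$ is at least $-C\sqrt\varepsilon$ for $y\le\varepsilon$. It is bounded below by a positive constant for $\varepsilon\le y\le1$. Thus

$$
\operatorname{Re}\gamma(\pm y)\gtrsim\varepsilon+y,\qquad 0\le y\le1,\tag{6.3}
$$

and this arc is disjoint from its negative.

By (6.2), the whole curve is uniformly close to the two circles $|z\mp i|=1$. The closeness holds in $C^1$ where $x$ is at distance at least $\frac12$ from $2\pi\mathbb Z$. There are therefore no other intersections.

A function holomorphic in a disk, continuous on its closure and injective on its boundary is injective on the closed disk (the Darboux–Picard theorem). So $z$ is injective, and Proposition 2.1 gives a smooth solution of (1.1). The velocity and pressure are bounded because $v$ is bounded in $A^0$. This proves part 3. The bounds on $\varepsilon$ follow from admissibility.

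### 6.4. The limit $t\uparrow0$

As $t\uparrow0$, the function $r(\cdot,t)$ converges uniformly to $r(\cdot,0)$, and $B^{1/2}\to\pm i$ away from $\zeta=1$. The two sheets of $z$ therefore converge uniformly to

$$
\mp i\int_1^\zeta\frac{d\zeta}{r(\zeta,0)} .
$$

The straining flow does not contribute to the modes $n\ge1$ of $r(\cdot,0)$, except through $\kappa$. By (5.2) and (5.6), $\sum n|r_n(0)|\lesssim L_0^{-1}$. The first limit map is thus $C^2$-close to $i(1-\zeta)$. Its image $\Omega_+$ is a strictly convex $C^2$ domain with $0\in\partial\Omega_+$. The domains $\pm\Omega_+$ lie on opposite sides of their common tangent at $0$. This proves part 1.

For part 2, put $\zeta=e^{-\varepsilon\cos w}$ with $|\operatorname{Re}w|\le\pi/2$. Locally uniformly in $w$, we have $B^{1/2}\to\tan(w/2)$, $r\to1$ and $v\to i$. Hence

$$
z/\varepsilon\to w+\sin w,\qquad U\to i\tan(w/2).
$$

The second limit is the complex velocity of $-\nabla^\perp\psi^H$. By (6.3) and the closeness to the two circles, no other part of the boundary stays within distance $O(\varepsilon)$ of the origin. The ends of the neck are $\pm z(1)=\pm(1+\pi/2+o(1))\varepsilon$.

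Finally, (5.2) and (5.6) give $\varepsilon\sum n|r_n|\to0$. By (6.2), the curvature at the ends of the neck is

$$
(1+o(1))\,\alpha'(0)=-(1+o(1))/\varepsilon .
$$

This completes the proof of Theorem 1.1. ∎
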